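\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\oX}{\overline{X}}
\newcommand{\ddc}{\tfrac{i}{2\pi}\partial\bar\partial}
\DeclareMathOperator{\vol}{vol}
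\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Green--Griffiths--Lang conjecture for arithmetic ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q45, 14G35, 22E40, 11F55}
\keywords{entire curves, ball quotients, toroidal compactifications, arithmetic lattices}

\begin{document}

\begin{abstract}
We consider smooth toroidal compactifications of quotients of the complex ball by arithmetic lattices. We prove the Green--Griffiths--Lang conjecture for all of them in dimension at least $40$, and for all but finitely many commensurability classes in the remaining dimensions. No passage to a finite cover is needed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
The guiding problem in complex hyperbolicity is to show that the positivity of the canonical bundle confines entire curves, i.e.\ non-constant holomorphic maps defined on $\C$, to an algebraic subset. Its standard form goes back to Green and Griffiths \cite{GG80} and Lang \cite{Lan86}.

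\begin{conjecture} \label{conj:ggl}
A projective manifold of general type has a proper Zariski closed subset that contains all entire curves and all positive-dimensional subvarieties that are not of general type.
\end{conjecture}

A proof for surfaces has recently been announced \cite{ECS26}. In higher dimension the conjecture is open.

A classical testing ground is provided by quotients $X=\Gamma\backslash\B^n$ of the complex ball. Here $n\geq 2$, and $\Gamma\subset \mathrm{PU}(n,1)$ is a torsion-free non-uniform lattice whose parabolic elements are unipotent. The toroidal compactification $\oX$ is then a projective manifold, and $D=\oX\setminus X$ is a disjoint union of abelian varieties. Bakker and Tsimerman \cite{BT18} showed that $\oX$ is always of general type if $n\geq 4$. The manifold $X$ is hyperbolic, but this says little about an entire curve that crosses $D$ infinitely often.

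Nadel \cite{Nad89} proved that all entire curves lie in the boundary once $\Gamma$ is replaced by a sufficiently small subgroup of finite index. Effective versions of this theorem, and its analogue for subvarieties, are due to Rousseau \cite{Rou16} for Siegel modular varieties, to Brunebarbe \cite{Bru20} for locally symmetric varieties, and to Bakker--Tsimerman \cite{BT18} and Cadorel \cite{Cad21} for ball quotients. For ball quotients, these results require a cover that is sufficiently ramified along $D$. We remove this requirement for arithmetic lattices:

\begin{theorem} \label{thm:main}
Let $\oX$ be the smooth toroidal compactification of $\Gamma\backslash\B^n$, where $\Gamma$ is arithmetic. If $n\geq 40$, there is a Zariski closed subset $Z\subsetneq \oX$ with the following properties.
\begin{enumerate}[(a)]
\item $\oX$ is Kobayashi hyperbolic modulo $Z$. In particular every entire curve in $\oX$ lies in $Z$.
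\item Every positive-dimensional subvariety of $\oX$ that is not contained in $Z$ is of general type.
\end{enumerate}
For $2\leq n\leq 39$ the same holds, except possibly for $\Gamma$ in a finite number of commensurability classes.
\end{theorem}

The theorem follows by combining Corollaries \ref{cor:large} and \ref{cor:finite} with Proposition \ref{prop:nadel}. The lattice $\Gamma$ need not be a congruence subgroup.

One cannot take $Z=D$ in general. In every dimension there are arithmetic examples with rational curves meeting $X$ (Example \ref{ex:level3}), so the theorem cannot come from a criterion for hyperbolicity modulo the boundary. Some exceptions in small dimension are also unavoidable: Hirzebruch \cite{Hir84} found a blow-up of an abelian surface that compactifies a ball quotient, and its lattice is arithmetic \cite{Hol86}.

Our argument does not cover non-arithmetic lattices. In $\mathrm{PU}(n,1)$ such lattices are known only for $n\leq 3$, see \cite{DM86, Der20}.

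\subsection{Strategy of the proof}
Put $L=\frac{1}{n+1}(K_{\oX}+D)$. By Nadel's method it is enough to show that $2L-D$ is big. As in Tai's work on $\mathcal A_g$ \cite{Tai82}, one can count the conditions imposed on a modular form by a high vanishing order along $D$. This reduces the problem to the inequality
$$
|D^n|<2^nL^n.
$$
Both sides are hyperbolic volumes. To each cusp we attach a family of horoballs with a size parameter $R$. The inequality then says that a point of the ball lies, on average, in fewer than one horoball of size $R=2\pi$.

The relation between $D^n$ and volumes of horoballs is used in \cite{Hwa04, BT18}, where the horoballs are small enough to be disjoint. For $R=2\pi$ they need not be disjoint, so we have to measure how much they overlap. We do this by a second moment argument, a device familiar from the geometry of numbers \cite{Rog55}. It leaves us with the task of counting the cusps $w$ that are close to a given cusp $v$.

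Seen from $v$, each $w$ has a horizontal position in $\C^{n-1}$. The main point is Lemma \ref{lem:integral}. If $\Gamma$ is arithmetic, the nearby cusps fall into a number of classes that is bounded independently of $n$ and $\Gamma$, and within a class the squared horizontal distances are integers after a bounded rescaling. Thus each class lies in a translate of an integral Euclidean lattice. Such a lattice has covolume at least one, while a ball of fixed radius in $\C^{n-1}$ has volume $c^{n-1}/(n-1)!$. The factorial makes the overlaps negligible. We use neither a formula for the covolume of $\Gamma$ nor a classification of maximal arithmetic groups.

\subsection{Structure of the paper}
Section \ref{sec:notation} fixes the conventions. Section \ref{sec:horoballs} applies to every lattice, and reduces the bigness of $2L-D$ to a count of neighbouring cusps. In Section \ref{sec:arithmetic} we carry out this count for arithmetic lattices. The version of Nadel's criterion that we need is proved in Appendix \ref{app:nadel}.

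\section{Basic notations} \label{sec:notation}

All varieties are complex and irreducible. A singular variety is of general type if a desingularisation is. A manifold is \emph{Kobayashi hyperbolic modulo $Z$} if the Kobayashi pseudodistance between two distinct points is positive unless both lie in $Z$. Commensurability of lattices is understood up to conjugation.

\begin{notation} \label{not:ball}
Let $n\geq 2$, and let $V$ be a complex vector space with a hermitian form $\langle\ ,\ \rangle$ of signature $(n,1)$, linear in the first variable. We set
$$
\B=\{[x]\in\PP(V) \mid \langle x,x\rangle<0\},\qquad \omega=-\ddc\log(-\langle x,x\rangle).
$$
Volumes, denoted by $\vol$, are taken with respect to $\omega^n$.

Throughout, $\Gamma\subset\mathrm{PU}(V)$ is a torsion-free non-uniform lattice, each of whose parabolic elements lifts to a unipotent element of $\mathrm{SU}(V)$. We identify a parabolic element with this lift. We write $X=\Gamma\backslash\B$, and $\oX=X\cup D$ for the toroidal compactification \cite{AMRT, Mok12}. The $\Q$-divisor
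$$
L=\tfrac{1}{n+1}(K_{\oX}+D)
$$
is nef, and $L^n=\vol(X)$ \cite{Mum77, Mok12}. By adjunction, $K_{\oX}+D$ is trivial on $D$.
\end{notation}

\begin{definition} \label{def:arithmetic}
We call $\Gamma$ \emph{arithmetic} if there are an imaginary quadratic field $E\subset\C$ and an identification $V=\C^{n+1}$ such that $\langle\ ,\ \rangle$ takes values in $E$ on $V_E:=E^{n+1}$, and the preimage of $\Gamma$ in $\mathrm{SU}(V)$ shares a subgroup of finite index with $\mathrm{SU}(V)\cap \mathrm{GL}_{n+1}(\sO_E)$.

We denote the discriminant of $E$ by $-\Delta$. Thus $\Delta\geq 3$ and $\im(\sO_E)=\frac{\sqrt\Delta}{2}\Z$.
\end{definition}

For non-uniform lattices this agrees with the general notion of arithmeticity, see \cite{ES14}. The commensurability class of $\Gamma$ depends only on $E$ and on the hermitian space $V_E$, taken up to multiplication of the form by a positive rational number.

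\begin{example} \label{ex:level3}
For any $n$ and $E$, consider the hermitian form
$$
\langle x,x'\rangle=i\sqrt{\Delta}\,(x_0\bar x_1'-x_1\bar x_0')+x_2\bar x_2'+\dots+x_n\bar x_n'.
$$
Let $\Gamma$ be the image of the group of all $\gamma\in \mathrm{SU}(V)\cap \mathrm{GL}_{n+1}(\sO_E)$ with $\gamma\equiv 1 \bmod 3$. If such a $\gamma$ is elliptic or parabolic, its eigenvalues are roots of unity by Kronecker's theorem. They are congruent to $1$ modulo $3$, hence equal to $1$. So $\Gamma$ is as in Notation \ref{not:ball}.

The principal congruence subgroup of level $3$ of $\mathrm{SL}_2(\Z)$ acts on the first two coordinates and embeds in $\Gamma$. The corresponding modular curve is $\PP^1$ minus four points, and its image closes up to a rational curve in $\oX$ that meets $X$.
\end{example}

\section{Horoballs and positivity} \label{sec:horoballs}

In this section $\Gamma$ is not assumed to be arithmetic.

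\subsection{Cusps: the setup}

\begin{setup} \label{setup}
A \emph{cusp} is an isotropic line in $V$ that is fixed by a parabolic element of $\Gamma$. Its stabiliser is a cocompact lattice in a Heisenberg group. The centre of this stabiliser is generated by $1+N_v$, where
$$
N_v(x)=i\langle x,v\rangle v
$$
for a vector $v$ spanning the line. This vector is unique up to a scalar of modulus one, and the choice of the scalar will play no role. We denote the cusp by $v$, its stabiliser by $\Gamma_v$, and the set of all cusps by $\sC$. For $R>0$ we define the horoball
$$
B_v(R)=\Bigl\{[x]\in\B \ \Big|\ \frac{2|\langle x,v\rangle|^2}{-\langle x,x\rangle}<R\Bigr\}.
$$
For $\gamma\in\Gamma$ we have $\gamma B_v(R)=B_{\gamma v}(R)$.

Given $v$, choose coordinates $(\xi,z,\eta)\in\C\oplus\C^{n-1}\oplus\C$ on $V$ such that $v=(1,0,0)$ and
$$
\langle(\xi,z,\eta),(\xi',z',\eta')\rangle=\xi\bar\eta'+z\cdot\bar z'+\eta\bar\xi'.
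$$
We represent the points of $\B$ by vectors $x=(\xi,z,1)$, and set
$$
u=-\langle x,x\rangle=-2\re\xi-|z|^2,\qquad y=\im\xi.
$$
Then $B_v(R)=\{u>2/R\}$. The Heisenberg group acts by
$$
(\xi,z)\mapsto(\xi-z\cdot\bar b-\tfrac12|b|^2+i\tau,\ z+b),\qquad b\in\C^{n-1},\ \tau\in\R,
$$
and preserves $u$. The element $1+N_v$ acts by $y\mapsto y+1$. The vectors $b$ coming from $\Gamma_v$ form a lattice $\Lambda_v\subset\C^{n-1}$. We denote by $A_v$ its covolume for the Lebesgue measure $dz$.

Along $z=0$ we have $\omega=\frac{i}{2\pi}\bigl(u^{-2}d\xi\wedge d\bar\xi+u^{-1}\sum dz_j\wedge d\bar z_j\bigr)$. By Heisenberg invariance, it follows that everywhere
\begin{equation} \label{eq:measure}
\omega^n=c_n\,u^{-n-1}\,du\,dy\,dz,\qquad c_n:=\frac{n!}{2\pi^n}.
\end{equation}
Hence
\begin{equation} \label{eq:cuspvolume}
\vol(\Gamma_v\backslash B_v(R))=\frac{c_nA_v}{n}\Bigl(\frac R2\Bigr)^n.
\end{equation}

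The boundary component associated to $v$ is $D_v=\C^{n-1}/\Lambda_v$. Local coordinates on $\oX$ near $D_v$ are $z$ and $q=e^{2\pi\xi}$, and $D_v=\{q=0\}$. The invariant function $e^{-2\pi u}=|q|^2e^{2\pi|z|^2}$ is a hermitian metric on the normal bundle of $D_v$. Thus $-D|_{D_v}$ is ample, with curvature form $i\sum dz_j\wedge d\bar z_j$, and
\begin{equation} \label{eq:delta}
\delta:=\sum_{v\in\Gamma\backslash\sC}(-D|_{D_v})^{n-1}=2^{n-1}(n-1)!\sum_{v\in\Gamma\backslash\sC}A_v.
\end{equation}
\end{setup}

\subsection{The average number of horoballs}

\begin{definition}
For $x\in\B$, let $\nu_R(x)$ be the number of cusps $v\in\sC$ such that $x\in B_v(R)$. This function descends to $X$, and we denote its mean value by
$$
\mu(R)=\frac{1}{\vol(X)}\int_X\nu_R\,\omega^n.
$$
\end{definition}

For every $\Gamma$-invariant measurable function $g\geq0$ on $\B$, unfolding gives
\begin{equation} \label{eq:unfold}
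\int_X\nu_R\,g\,\omega^n=\sum_{v\in\Gamma\backslash\sC}\int_{\Gamma_v\backslash B_v(R)}g\,\omega^n.
\end{equation}
Taking $g=1$ and comparing \eqref{eq:cuspvolume} with \eqref{eq:delta}, we find
\begin{equation} \label{eq:mu}
\mu(R)=\Bigl(\frac{R}{4\pi}\Bigr)^n\frac{\delta}{L^n}.
\end{equation}

\begin{proposition} \label{prop:big}
If $\mu(2\pi)<1$, then $2L-D$ is big.
\end{proposition}

\begin{proof}
Let $k$ be a positive multiple of $n+1$. Then $2kL$ is a Cartier divisor that is trivial on $D$. Restricting successively to $D$, we obtain
$$
h^0(\oX,k(2L-D))\geq h^0(\oX,2kL)-\sum_{j=0}^{k-1}h^0(D,\sO_D(-jD)).
$$
For $j\geq 1$, Riemann--Roch on the abelian varieties $D_v$ gives $h^0(D,\sO_D(-jD))=j^{n-1}\delta/(n-1)!$. Since $L$ is nef, the right hand side equals
$$
\frac{2^nL^n-\delta}{n!}\,k^n+O(k^{n-1}).
$$
By \eqref{eq:mu} we have $2^nL^n-\delta=2^nL^n(1-\mu(2\pi))>0$.
\end{proof}

\subsection{Overlapping horoballs}
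A non-trivial element of $\Gamma_v$ fixes no cusp other than $v$. So $\Gamma_v$ acts freely on $\sC\setminus\{v\}$, and we set
$$
\theta_v(R)=\sum_{w\in\Gamma_v\backslash(\sC\setminus\{v\})}\frac{\vol(B_v(R)\cap B_w(R))}{\vol(\Gamma_v\backslash B_v(R))}.
$$

\begin{lemma} \label{lem:moment}
For every $R>0$ one has $\mu(R)\leq 1+\max_v\theta_v(R)$.
\end{lemma}

\begin{proof}
On $B_v(R)$, the function $\nu_R-1$ is the sum of the characteristic functions of the $B_w(R)$ with $w\neq v$. Applying \eqref{eq:unfold} to $g=\nu_R$ and unfolding the action of $\Gamma_v$, we get
$$
\int_X\nu_R^2\,\omega^n=\sum_{v\in\Gamma\backslash\sC}(1+\theta_v(R))\vol(\Gamma_v\backslash B_v(R))
\leq\bigl(1+\max_v\theta_v(R)\bigr)\,\mu(R)\vol(X).
$$
By the Cauchy--Schwarz inequality, the left hand side is at least $\mu(R)^2\vol(X)$.
\end{proof}

Since $V$ has signature $(n,1)$, two distinct cusps are never orthogonal. The size of their product controls the overlap:

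\begin{lemma} \label{lem:overlap}
Let $v\neq w$ be cusps, and set $m=|\langle v,w\rangle|^2$. If $m\geq R^2$, then $B_v(R)\cap B_w(R)$ is empty. In any case,
$$
\frac{\vol(B_v(R)\cap B_w(R))}{\vol(\Gamma_v\backslash B_v(R))}\leq\frac{4}{A_v\sqrt m\,(n-1)!}\Bigl(\frac{\pi R}{2m}\Bigr)^{n-1}.
$$
\end{lemma}

\begin{proof}
We can choose the coordinates of Setup \ref{setup} such that $w=(0,0,c)$ with $|c|^2=m$. Then $B_w(R)=\{2m|\xi|^2<Ru\}$. Write $u=2h/R$ and $\beta=R/\sqrt m$. The intersection of the two horoballs is given by
$$
h>1,\qquad|\xi|<\sqrt{h/m}.
$$
Since $\re\xi=-(u+|z|^2)/2$, its points satisfy
$$
|y|<\sqrt{h/m},\qquad |z|^2<u\Bigl(\frac{\beta}{\sqrt h}-1\Bigr)\leq\frac{u(\beta-1)}{\sqrt h}.
$$
This is impossible if $\beta\leq1$, which proves the first statement.

Let $\beta>1$. The ball $\{|z|^2<r\}\subset\C^{n-1}$ has volume $(\pi r)^{n-1}/(n-1)!$, and $u^{-2}du=\frac R2h^{-2}dh$. So \eqref{eq:measure} yields
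\begin{align*}
\vol(B_v(R)\cap B_w(R))
&\leq c_n\frac{(\pi(\beta-1))^{n-1}}{(n-1)!}\int_1^\infty 2\sqrt{\frac hm}\;h^{-\frac{n-1}{2}}\,\frac{R}{2h^2}\,dh\\
&= c_n\frac{(\pi(\beta-1))^{n-1}}{(n-1)!}\cdot\frac{2\beta}{n}.
\end{align*}
Dividing by \eqref{eq:cuspvolume}, we obtain the upper bound
$$
\frac{4}{A_v\sqrt m\,(n-1)!}\Bigl(\frac{2\pi(\beta-1)}{R}\Bigr)^{n-1}.
$$
It remains to note that $\beta-1\leq\beta^2/4=R^2/(4m)$.
\end{proof}

\section{Arithmetic lattices} \label{sec:arithmetic}

\subsection{Notation} \label{subsec:notation}
From now on $\Gamma$ is arithmetic, with $E$, $\Delta$ and $V_E$ as in Definition \ref{def:arithmetic}. Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\mathrm{SU}(V)$.

Every unipotent element of $\widetilde\Gamma$ has a power with entries in $\sO_E$. Taking logarithms, we see that the element itself lies in $\mathrm{GL}(V_E)$. The lattice $\sO_E^{n+1}$ has only finitely many translates under $\widetilde\Gamma\cap\mathrm{GL}(V_E)$. Their sum is an $\sO_E$-lattice
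$$
H\subset V_E
$$
that is preserved by all unipotent elements of $\widetilde\Gamma$. In particular every $N_w$ is an endomorphism of $H$, and every cusp is a line defined over $E$. For distinct cusps $w,w'$ we obtain
\begin{equation} \label{eq:integer}
|\langle w,w'\rangle|^2=-\tr(N_wN_{w'})\in\sO_E\cap\R_{>0}=\Z_{>0}.
\end{equation}

We now fix a cusp $v$ and coordinates as in Setup \ref{setup}. For an integer $m\geq1$ we put
$$
\sC_m=\{w\in\sC \mid |\langle v,w\rangle|^2=m\}.
$$
A cusp $w\in\sC_m$ can be written as
$$
w=c_w\,w^\circ,\qquad |c_w|^2=m,\qquad w^\circ=(-\tfrac12|z_w|^2+iy_w,\ z_w,\ 1),
$$
with $y_w\in\R$ and $z_w\in\C^{n-1}$. We call $z_w$ the \emph{horizontal position} of $w$. The group $\Gamma_v$ acts on horizontal positions through the translations by $\Lambda_v$. Finally we define a quadratic form on the real vector space $\C^{n-1}$ by
$$
Q_m(z)=\frac{m}{\sqrt\Delta}\,|z|^2.
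$$

\subsection{Integrality of horizontal distances}

\begin{lemma} \label{lem:integral}
There is a partition of $\sC_m$ into $\Gamma_v$-invariant subsets $\sC_{m,\fa}$, indexed by the ideals $\fa\subset\sO_E$ dividing $m$, such that
$$
Q_m(z_w-z_{w'})\in\Z\qquad\text{for all } w,w'\in\sC_{m,\fa}.
$$
\end{lemma}

\begin{proof}
Let $\fp$ be a maximal ideal of $\sO_E$. The localisation $H_\fp$ is a free module over the discrete valuation ring $\sO_{E,\fp}$. For each cusp $w$, choose a generator $x_w$ of $H_\fp\cap\C w$. Since $N_w$ preserves $H_\fp$ and has image $\C w$, we can write
$$
N_w(x)=\varphi_w(x)\,x_w
$$
with a linear form $\varphi_w\colon H_\fp\to\sO_{E,\fp}$. For $w\in\sC_m$ we have
\begin{equation} \label{eq:factor}
-m=\tr(N_vN_w)=\varphi_v(x_w)\,\varphi_w(x_v).
\end{equation}
So the integer $e_\fp(w):=\ord_\fp\varphi_v(x_w)$, which does not depend on the chosen generators, lies between $0$ and $\ord_\fp m$. Thus
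$$
\fa(w):=\prod_\fp\fp^{e_\fp(w)}
$$
is an ideal dividing $m$, and we define $\sC_{m,\fa}=\{w\in\sC_m\mid\fa(w)=\fa\}$. An element $\gamma\in\Gamma_v$ preserves $H$ and fixes the vector $v$. Hence $\gamma x_w$ generates $H_\fp\cap\C\gamma w$, and $\varphi_v\circ\gamma=\varphi_v$. This shows that $\sC_{m,\fa}$ is $\Gamma_v$-invariant.

Let now $w,w'\in\sC_{m,\fa}$, and consider
$$
T:=\tr(N_vN_wN_{w'})=\varphi_v(x_w)\,\varphi_w(x_{w'})\,\varphi_{w'}(x_v).
$$
The middle factor is integral at $\fp$. Applying \eqref{eq:factor} to $w'$, we get
$$
\ord_\fp T\geq e_\fp(w)+\bigl(\ord_\fp m-e_\fp(w')\bigr)=\ord_\fp m.
$$
This holds for every $\fp$, so $T\in m\sO_E$. In particular $\im T\in\frac{m\sqrt\Delta}{2}\Z$.

On the other hand, the definition of the operators $N_w$ gives
$$
T=-i\,\langle w,v\rangle\langle w',w\rangle\langle v,w'\rangle=-i\,m^2\langle w'^\circ,w^\circ\rangle.
$$
Since $\re\langle w'^\circ,w^\circ\rangle=-\frac12|z_w-z_{w'}|^2$, we obtain
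$$
\im T=\frac{m^2}{2}|z_w-z_{w'}|^2=\frac{m\sqrt\Delta}{2}\,Q_m(z_w-z_{w'}),
$$
and the lemma follows.
\end{proof}

\begin{lemma} \label{lem:count}
Assume that $\sC_{m,\fa}$ is not empty, and let $M\subset\C^{n-1}$ be the group generated by the differences $z_w-z_{w'}$ with $w,w'\in\sC_{m,\fa}$. Then the following holds:
\begin{enumerate}[(a)]
\item $M$ is a lattice of rank $2n-2$, and the bilinear form
$$
b(s,t)=Q_m(s)+Q_m(t)-Q_m(s-t)
$$
is integral on $M$. So its Gram determinant $\det M$ is a positive integer.
\item The number of $\Gamma_v$-orbits in $\sC_{m,\fa}$ is at most
$$
\frac{m\,A_v}{\sqrt{\det M}}\Bigl(\frac{2m}{\sqrt\Delta}\Bigr)^{n-1}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $P$ be the set of horizontal positions of the cusps in $\sC_{m,\fa}$, and fix $z_0\in P$. The vectors $z-z_0$ with $z\in P$ generate $M$. By Lemma \ref{lem:integral}, the form $b$ takes an integer value on each pair of these generators, so it is integral on $M$. Since $P$ is invariant under $\Lambda_v$, we have $\Lambda_v\subset M$. Consequently $M$ lies between $\Lambda_v$ and the $b$-dual lattice of $\Lambda_v$, so it is a lattice.

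(b) The form $b$ is $2m/\sqrt\Delta$ times the Euclidean scalar product. Hence $M$ has covolume $\sqrt{\det M}\,(\sqrt\Delta/(2m))^{n-1}$. As $P\subset z_0+M$, we get
$$
\#(P/\Lambda_v)\leq[M:\Lambda_v]=\frac{A_v}{\sqrt{\det M}}\Bigl(\frac{2m}{\sqrt\Delta}\Bigr)^{n-1}.
$$
It remains to count the cusps with a given horizontal position. If $w\neq w'$ are in $\sC_m$ and $z_w=z_{w'}$, then
$$
m\,|y_w-y_{w'}|=|\langle w,w'\rangle|\geq1
$$
by \eqref{eq:integer}. The centre of $\Gamma_v$ fixes $z_w$ and translates $y_w$ by the integers. So these cusps form at most $m$ orbits under the centre.
\end{proof}

\subsection{Bigness of $2L-D$}

\begin{proposition} \label{prop:estimate}
Suppose that $2L-D$ is not big. Then there exist a cusp $v$, an integer $m\leq48$ and a non-empty set $\sC_{m,\fa}$ such that the lattice $M$ of Lemma \ref{lem:count} satisfies
\begin{equation} \label{eq:estimate}
1\leq\Bigl(\frac{9}{10}\Bigr)^n+\frac{9\cdot10^4}{(n-1)!\,\sqrt{\det M}}\Bigl(\frac{2\pi^2}{\sqrt\Delta}\Bigr)^{n-1}.
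\end{equation}
\end{proposition}

\begin{proof}
We use the horoballs of size $R=7$. Choose $v$ such that $\theta_v(7)$ is maximal. By Proposition \ref{prop:big}, formula \eqref{eq:mu} and Lemma \ref{lem:moment}, we have
\begin{equation} \label{eq:start}
1\leq\mu(2\pi)=\Bigl(\frac{2\pi}{7}\Bigr)^n\mu(7)\leq\Bigl(\frac{2\pi}{7}\Bigr)^n\bigl(1+\theta_v(7)\bigr).
\end{equation}
In particular $\theta_v(7)>0$. By Lemma \ref{lem:overlap} and \eqref{eq:integer}, only the cusps in $\sC_1,\dots,\sC_{48}$ contribute to $\theta_v(7)$. So at least one of the sets $\sC_{m,\fa}$ with $m\leq 48$ is non-empty. Among the corresponding lattices, let $M$ be one with minimal determinant.

Let $d(m)$ be the number of positive divisors of $m$. A prime power $p^e$ has $(e+1)^2$, $e+1$ or $2e+1$ ideal divisors in $\sO_E$, according to whether $p$ is split, inert or ramified. So $m$ has at most $d(m)^2$ ideal divisors. Multiplying the bounds of Lemmas \ref{lem:overlap} and \ref{lem:count}, we see that $A_v$ cancels, and
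$$
\theta_v(7)\leq\Bigl(\sum_{m=1}^{48}4\,d(m)^2\sqrt m\Bigr)\frac{1}{(n-1)!\,\sqrt{\det M}}\Bigl(\frac{7\pi}{\sqrt\Delta}\Bigr)^{n-1}.
$$
For $m\leq48$ we have $d(m)\leq10$. Moreover $\sum_{m=1}^{48}\sqrt m\leq\int_0^{49}\sqrt t\,dt<229$. Thus the first factor is less than $10^5$. Inserting this in \eqref{eq:start} and using $2\pi/7<9/10$ gives \eqref{eq:estimate}.
\end{proof}

\begin{corollary} \label{cor:large}
If $\Gamma$ is arithmetic and $n\geq40$, then $2L-D$ is big.
\end{corollary}

\begin{proof}
We have $\det M\geq1$ and $2\pi^2/\sqrt\Delta\leq2\pi^2/\sqrt3<11.4$. So the right hand side of \eqref{eq:estimate} is at most
$$
0.9^n+9\cdot10^4\cdot\frac{11.4^{\,n-1}}{(n-1)!}.
$$
This expression decreases with $n$ for $n\geq40$. Since $0.9^{40}<0.02$, $11.4^{39}<1.7\cdot10^{41}$ and $39!>2\cdot10^{46}$, its value at $n=40$ is less than $0.8$. Hence \eqref{eq:estimate} cannot hold.
\end{proof}

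\begin{corollary} \label{cor:finite}
The arithmetic lattices $\Gamma$ for which $2L-D$ is not big, in all dimensions $n\geq2$ together, lie in finitely many commensurability classes.
\end{corollary}

\begin{proof}
Let $\Gamma$ be such a lattice, and take $v$, $m$ and $M$ from Proposition \ref{prop:estimate}. We have $n\leq39$ by Corollary \ref{cor:large}. Since $(9/10)^n\leq0.81$, the inequality \eqref{eq:estimate} bounds both $\Delta$ and $\det M$ by absolute constants. By Hermite's theorem, there are only finitely many isometry classes of positive definite integral lattices of bounded rank and determinant. So there are finitely many possibilities for $n$, for $E$, and for the rational quadratic space $(M\otimes\Q,Q_m)$. We show that these data determine the commensurability class of $\Gamma$.

Multiplying $v$ by a scalar of modulus one, we can write $v=tv_0$ with $v_0\in V_E$ and $t>0$. Since $N_v$ is defined over $E$, we have $it^2\in E$. Thus $t^2\in\sqrt\Delta\cdot\Q$, and
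$$
a:=\frac{m}{t^2\sqrt\Delta}
$$
is a positive rational number. Consider the hermitian $E$-vector space
$$
U=(V_E\cap v^\perp)/Ev_0\ \subset\ v^\perp/\C v=\C^{n-1}.
$$
For a cusp $w\neq v$, the vector $tw^\circ$ spans a line defined over $E$ and satisfies $\langle tw^\circ,v_0\rangle=1$. Hence it lies in $V_E$. Taking differences gives $tM\subset U$. Comparing ranks, we see that multiplication by $t$ is an isomorphism $M\otimes\Q\to U$. It takes $Q_m$ to the quadratic form $x\mapsto a\langle x,x\rangle$.

By Jacobson's theorem \cite{Jac40}, a hermitian form $h$ over $E$ is determined up to isometry by the quadratic form $x\mapsto h(x,x)$ over $\Q$. So our data determine $(U,a\langle\ ,\ \rangle)$. They therefore determine $(V_E,a\langle\ ,\ \rangle)$, which is the orthogonal sum of this space and a hyperbolic plane. This fixes the commensurability class.
\end{proof}

\appendix

\section{Nadel's criterion} \label{app:nadel}

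The next statement rests on Nadel's idea \cite{Nad89} of multiplying the Bergman metric by a power of the norm of a cusp form. Variants can be found in \cite{Rou16, BT18, Bru20, Cad21}. We give the proof because the precise coefficient of $D$ matters for us.

\begin{proposition} \label{prop:nadel}
In the situation of Notation \ref{not:ball}, suppose that $2L-D$ is big. Then there is a Zariski closed subset $Z\subsetneq\oX$ with the properties (a) and (b) of Theorem \ref{thm:main}.
\end{proposition}

\begin{proof}
Bigness is an open condition. So there are positive integers $k$ and $j$, with $k$ divisible by $n+1$ and $k<2j$, and a non-zero section $s$ of $kL$ that vanishes to order at least $j$ along $D$. Let $Z$ be its zero set; it contains $D$.

The volume form $\omega^n$ induces a metric on $K_X$ with curvature $(n+1)\omega$, hence a metric on $kL|_X$ with curvature $k\omega$. Choose a real number $\alpha$ with $1/j<\alpha<2/k$, and set $\psi=\|s\|^{2\alpha}$. On $X\setminus Z$ we have
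\begin{equation} \label{eq:psi}
\ddc\log\psi=-\alpha k\,\omega.
\end{equation}

Near a point of $D$ we use the coordinates $(q,z)$ of Setup \ref{setup}, in which $u=O(-\log|q|)$. The bundle $K_{\oX}+D$ is generated by $d\xi\wedge dz_1\wedge\dots\wedge dz_{n-1}$. By \eqref{eq:measure}, the squared norm of this generator is a constant multiple of $u^{n+1}$. Thus
$$
\psi\leq C|q|^{2\alpha j}u^{\alpha k},\qquad
\omega\leq C\Bigl(\frac{i\,dq\wedge d\bar q}{|q|^2}+\sum_l i\,dz_l\wedge d\bar z_l\Bigr).
$$
Since $\alpha j>1$, the function $\psi$ and the forms $\psi\,\omega^p$, for $1\leq p\leq n$, extend continuously to $\oX$ and vanish along $Z$.

Let now $Y$ be a complex manifold of dimension $p\geq 1$, and let $f\colon Y\to\oX$ be holomorphic. In local coordinates on $Y$, the form $f^*(\psi\,\omega^p)$ has a continuous density $\phi\geq0$. It is positive exactly where $f$ is an immersion into $X\setminus Z$. A totally geodesic ball of dimension $p$ has Ricci form $-(p+1)\omega$. By the Gauss equation, every complex submanifold of $\B$ of dimension $p$ has Ricci form at most $-(p+1)\omega$. Together with \eqref{eq:psi}, this gives
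\begin{equation} \label{eq:curvature}
\ddc\log\phi\geq(p+1-\alpha k)\,f^*\omega\qquad\text{on }\{\phi>0\},
\end{equation}
and $p+1-\alpha k\geq2-\alpha k>0$.

(a) Let $Y$ be the unit disc. Since $\psi$ is bounded, \eqref{eq:curvature} shows that the continuous pseudometric $f^*(\psi\,\omega)$ has curvature at most $-c$ wherever it is positive, with $c>0$ independent of $f$. By the Ahlfors--Schwarz lemma, it is bounded by a fixed multiple of the Poincar\'e metric. So the Kobayashi pseudodistance of $\oX$ dominates a positive multiple of the pseudodistance defined by $\psi\,\omega$. This form is positive definite outside $Z$, hence $\oX$ is Kobayashi hyperbolic modulo $Z$.

(b) Let $f\colon Y\to\oX$ be a desingularisation of a subvariety of dimension $p\geq1$ that is not contained in $Z$. The functions $\log\phi$ are locally bounded above. By \eqref{eq:curvature} they are strictly plurisubharmonic outside a proper analytic subset, so they are plurisubharmonic everywhere. They are the local weights of a singular metric on $K_Y$, whose curvature current $\Theta$ is positive, and is smooth and strictly positive on a dense open set. By Boucksom's theorem \cite[Thm.~1.2]{Bou02}, the volume of a line bundle with a positive curvature current $\Theta$ is at least $\int_Y\Theta_{\mathrm{ac}}^p$, where $\Theta_{\mathrm{ac}}$ is the absolutely continuous part. This integral is positive, so $K_Y$ is big.
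\end{proof}

\end{document}
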